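# An endpoint bound for the growth of Sobolev norms for periodic generalized KdV, and its optimality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $H^1$-bounded solutions of the periodic generalized KdV equation satisfy $\|u(t)\|_{H^s}=O(t^{(s-1)/2})$, for every real $s>1$ and every polynomial nonlinearity. For $s\ge2$ we prove matching lower bounds for the uniform form of this estimate. We also obtain quasi-invariance of the Gaussian measures $\mu_s$ in the whole finite-energy range $s>3/2$. The proofs use a periodic Airy Strichartz estimate in $L^5$ with no loss of derivatives.

## 1. Introduction

We consider real solutions of
$$\partial_tu-\partial_x^3u+\partial_xf(u)=0,\qquad x\in\mathbb T=\mathbb R/2\pi\mathbb Z,\tag{1.1}$$
where $f$ is a real polynomial. After a translation in $x$ we may assume $f(u)=\sum_{d\ge3}c_du^{d-1}$. Tori carry normalized measure, $\langle x\rangle=(1+x^2)^{1/2}$, and
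$$\|u\|_{\dot H^s}^2=\sum_n|n|^{2s}|\hat u(n)|^2,\qquad \|u\|_{H^s}^2=\|u\|_{L^2}^2+\|u\|_{\dot H^s}^2 .$$
The mean, the $L^2$ norm and the Hamiltonian are conserved. They bound the $H^1$ norm for all time if the data are small in $H^1$, or if the equation is defocusing ($f$ has odd degree and positive leading coefficient).

### Previous results

For $H^1$-bounded solutions, the following bounds on $\|u(t)\|_{H^s}$ are known.

- Staffilani [15] proved $O(t^{2s})$ for pure powers.
- Oh and Stefanov [13] proved $O(t^{s-1+\varepsilon})$ for all polynomials $f$ and all real $s>1$.
- Planchon, Tzvetkov and Visciglia [14] proved $O(t^{(s-1)/2+\varepsilon})$ for integers $s\ge2$ and $f(u)=u^{p+1}$ with $p\ge4$ even. They note that other powers and signs can be treated in the same way.

To our knowledge the last two are the best bounds in their respective settings. The paper [14] also proves quasi-invariance of $\mu_s$ for integers $s\ge2$.

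### New results

**Theorem 1 (endpoint bound).** Let $s>1$ be real. Let $u$ be an $H^s$ solution of (1.1) on an interval $I\ni0$, with $\sup_I\|u\|_{H^1}\le R$. There is $C=C(f,s,R)$ such that, for $t\in I$,
$$\Big|\|u(t)\|_{H^s}^{\frac2{s-1}}-\|u(0)\|_{H^s}^{\frac2{s-1}}\Big|\le C(1+|t|)\qquad\text{if }s\ge2,\tag{1.2}$$
$$\Big|\|u(t)\|_{H^s}^2-\|u(0)\|_{H^s}^2\Big|\le C(1+|t|)^{s-1}\qquad\text{if }1<s<2.\tag{1.3}$$
In particular, for every $s>1$,
$$\|u(t)\|_{H^s}\le C\|u(0)\|_{H^s}+C(1+|t|)^{\frac{s-1}2}.\tag{1.4}$$

This removes the $\varepsilon$ in the setting of [14] and halves the exponent in the general setting of [13]. The next theorem shows that these estimates are optimal.

**Theorem 2 (optimality).** Let $s\ge2$ and $R>0$. The solutions below are smooth and global, with $\sup_t\|u(t)\|_{H^1}\le R$.

(a) Let $\deg f\ge4$. There is $c>0$ such that for every $T>0$ some solution satisfies
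$$\|u(T)\|_{H^s}^{\frac2{s-1}}-\|u(0)\|_{H^s}^{\frac2{s-1}}\ge cT.$$

(b) Let $f(u)=u^4+O(u^5)$ as $u\to0$; examples are $u^4$ and the defocusing $u^4+u^5$. For every $K\ge2$ there are $c>0$, times $T_N\to\infty$ and solutions $u_N$ with
$$\|u_N(T_N)\|_{H^s}\ge K\|u_N(0)\|_{H^s}+c\,T_N^{\frac{s-1}2}.$$

Thus (1.2) is sharp for every equation treated in [14]. For the equations in (b), the last term of (1.4) cannot be replaced by $o(|t|^{(s-1)/2})$, whatever the constant $C(f,s,R)$. The solutions in Theorem 2 depend on the time considered. We do not construct a single unbounded orbit.

Next let $f(u)=u^{p+1}$ with $p\ge4$ even, and let $\Phi(t)$ be the flow of (1.1). Let $\pi_M$ be the projection onto frequencies $|n|\le M$, and let $\Phi_M(t)$ be the flow with nonlinearity $\pi_M\partial_xf(\pi_Mu)$. Let $\mu_s$ be the law of $\sum_{n\ne0}\langle n\rangle^{-s}g_ne^{inx}$, where $(g_n)_{n>0}$ are independent standard complex Gaussians and $g_{-n}=\overline{g_n}$. Put $E(u)=\sum\langle n\rangle^{2s}|\hat u(n)|^2$.

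**Theorem 3 (Gaussian measures).** Let $s>3/2$ and $t\in\mathbb R$. The limit
$$G_t(\varphi)=\lim_{M\to\infty}\big[E(\pi_M\Phi_M(t)\varphi)-E(\pi_M\varphi)\big]$$
exists $\mu_s$-almost surely, and $\mu_s(\Phi(t)A)=\int_Ae^{-G_t/2}\,d\mu_s$ for Borel sets $A$. On each ball of $H^1$, the function $e^{|G_t|}$ belongs to $L^q(\mu_s)$ for all $q<\infty$, and it is bounded there if $s\le2$.

For $s\le3/2$ the Hamiltonian is infinite $\mu_s$-almost surely. So Theorem 3 covers the whole range in which the energy cutoff of [14] makes sense.

The analytic input is the following estimate.

**Theorem 4.** Let $2\le q<3+\sqrt5$. Let $\Gamma\subset\mathbb Z^2$ be a finite subset of the graph of a strictly convex $C^1$ function $h$ on an interval. Then
$$\Big\|\sum_{\xi\in\Gamma}a_\xi e^{i\xi\cdot z}\Big\|_{L^q(\mathbb T^2)}\le C_q\|a\|_{\ell^2},$$
where $C_q$ depends only on $q$.

For the curve $(n,n^3)$, Bourgain [2] proved the $L^4$ estimate, and the $L^6$ estimate with an $\varepsilon$-loss. For the parabola, Deng, Fan, Guo, Guo and Luo [10] recently obtained lossless estimates for all $q<6$. We need the cubic curve, but only for some $q>5$, and we give a short direct proof.

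**Credit for ideas.** Section 2 takes from Cushman, Demeter and Wu [9] the idea of cutting a convex curve into blocks of equal mass and projecting onto cones. It also uses the superorthogonality argument of [11]. The correction terms in Section 4 follow the I-method [4]. Theorem 2(b) follows the strategy of [6], with a closed resonant set and a finite-dimensional model, and uses the perfect state transfer couplings of [3]. Section 6 follows the scheme of [14].

## 2. Proof of Theorem 4

We write $\|(g_j)\|_{L^q\ell^m}=\|(\sum_j|g_j|^m)^{1/m}\|_{L^q}$.

**Lemma 2.1.** Let $H_1,\dots,H_r$ be Fourier projections on $\mathbb T^2$ onto open or closed half-planes. For $1<\rho<\infty$ and $\varepsilon>0$,
$$\|H_j\|_{L^\rho\to L^\rho}\le C_\rho,\qquad \|(H_jg_j)\|_{L^4\ell^2}\le C_\varepsilon r^\varepsilon\|(g_j)\|_{L^4\ell^2}.$$

*Proof.* On $\mathbb R^2$ these are M. Riesz's theorem and the quantitative Meyer lemma (see [1]). We recall the proof of the latter. After modulation it suffices to treat Hilbert transforms $\mathcal H_j$ in $r$ directions. Let $\mathcal M$ be the maximal operator over segments in these directions. The Córdoba–Fefferman inequality [7] gives, for $\rho>1$ and $W\ge0$,
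$$\sum_j\int|\mathcal H_jg_j|^2W\le C_\rho\int\sum_j|g_j|^2(\mathcal MW^\rho)^{1/\rho}.$$
Katz [12] proved $\|\mathcal M\|_{L^2\to L^2}\le C\log(2r)$, and trivially $\|\mathcal M\|_{L^{3/2}\to L^{3/2}}\le Cr$. By interpolation, $\mathcal M$ has norm $O_\varepsilon(r^\varepsilon)$ on $L^{2/\rho}$ if $\rho$ is close enough to $1$. Now take the supremum over $\|W\|_{L^2}=1$.

To pass to $\mathbb T^2$, let the $g_j$ be trigonometric polynomials. Move each boundary line off the spectrum of $g_j$ without changing $H_jg_j$. Apply the planar inequalities to $g_j(z)\chi(\eta z)$, with $0\neq\hat\chi\in C_c^\infty$, and let $\eta\to0$. ∎

We may assume $4<q<3+\sqrt5$. Fix $\Gamma$, and let $K<\infty$ be the best constant in Theorem 4 for this set. Let $r\ge2$ be an integer, to be chosen depending only on $q$. We may assume $K\ge r$. Implicit constants in this section depend only on $q$ and $\varepsilon$.

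Let $\|a\|_{\ell^2}=1$. The terms with $|a_\xi|^2>1/r$ contribute at most $r^{1/2}$ in $L^\infty$. Let $F$ be the sum of the remaining terms. Order them from left to right and cut them into consecutive blocks, closing a block as soon as its mass $\sum|a_\xi|^2$ reaches $1/r$. This gives $F=\sum_jF_j$ with at most $r+1$ blocks and $\|F_j\|_{L^2}^2\le2/r$. Hence
$$\|(F_j)\|_{L^q\ell^q}\lesssim Kr^{\frac1q-\frac12}.\tag{2.1}$$
Let $[x_j,x_j']$ be the smallest interval containing the first coordinates of block $j$. Then $x_j'<x_{j+1}$.

**Step 1: cones.** The sets
$$\{\xi:\ \xi_1\ne0,\ h'(x_j)\le\xi_2/\xi_1\le h'(x_j')\}$$
are pairwise disjoint. Let $Q_j$ be the corresponding Fourier projections. The mean value theorem gives $Q_j|F_j|^2=|F_j|^2-\|F_j\|_{L^2}^2$.

The map $(g_j)\mapsto\sum Q_jg_j$ has norm at most $1$ from $L^2\ell^2$ to $L^2$. Each $Q_j$ is a sum of two products of three half-plane projections, so the map has norm at most $C_\rho r$ from $L^\rho\ell^\rho$ to $L^\rho$. Interpolating with $\rho$ large, its norm from $L^{q/2}\ell^{q/2}$ to $L^{q/2}$ is $O(r^{1-4/q+\varepsilon})$. Therefore
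$$\|(F_j)\|_{L^q\ell^2}^2\lesssim1+r^{1-\frac4q+\varepsilon}\|(F_j)\|_{L^q\ell^q}^2.$$
By (2.1) and $K\ge r$,
$$\|(F_j)\|_{L^q\ell^2}\lesssim Kr^{-\frac1q+\varepsilon}.\tag{2.2}$$

**Step 2: triangles.** Let $T_j$ be the closed triangle bounded by the tangents to the graph at $x_j$ and $x_j'$ and by the chord line $L_j$. If $x_j=x_j'$, then $T_j$ is a point and $L_j$ is the tangent there. Let $P_j$ be the Fourier projection onto $T_j$, so that $P_jF_j=F_j$. We claim that
$$\Big\|\sum_jG_j\Big\|_{L^4}\lesssim\|(G_j)\|_{L^4\ell^2}\qquad\text{whenever }G_j=P_jG_j.\tag{2.3}$$

The triangle $T_j$ lies on or below $L_j$, and every other $T_i$ lies strictly above $L_j$. Indeed, let $i<j$. Then $T_i$ lies on or above the tangent at $x_i'$. This tangent is strictly above $L_j$ at $x_i'$ and has smaller slope, so it is strictly above $L_j$ over $[x_i,x_i']$. The case $i>j$ is symmetric.

Now take points $\eta_1,\dots,\eta_4$ in four different triangles, ordered from left to right. By the previous paragraph, the slopes between consecutive points increase strictly. If two of the points had the same sum as the other two, the order of the first coordinates would force $\eta_2-\eta_1=\eta_4-\eta_3$, which is impossible. Thus $\int G_i\overline{G_j}G_k\overline{G_l}=0$ when $i,j,k,l$ are distinct.

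Put $G=\sum G_j$ and $S=(\sum|G_j|^2)^{1/2}$. By inclusion–exclusion, the sum of $G_i\overline{G_j}G_k\overline{G_l}$ over distinct indices equals
$$|G|^4+O(S^2|G|^2+S^3|G|+S^4).$$
Here each group of $m\ge2$ identified indices contributes a factor of modulus at most $S^m$. Integrating and applying Young's inequality gives (2.3).

**Step 3: interpolation.** Each $P_j$ is a product of three half-plane projections. By (2.3) and Lemma 2.1, the map $(g_j)\mapsto\sum P_jg_j$ has norm $O(r^\varepsilon)$ from $L^4\ell^2$ to $L^4$. It has norm at most $C_\rho r$ from $L^\rho\ell^\rho$ to $L^\rho$. So it has norm $O_\rho(r^{\theta+\varepsilon})$ from $L^q\ell^m$ to $L^q$, where
$$\frac1q=\frac{1-\theta}4+\frac\theta\rho,\qquad\frac1m=\frac{1-\theta}2+\frac\theta\rho\le\frac2q.$$
As $\rho\to\infty$ we have $\theta\to1-4/q$. Since $\ell^{q/2}\subset\ell^m$,
$$\|F\|_{L^q}\lesssim r^{1-\frac4q+2\varepsilon}\|(F_j)\|_{L^q\ell^{q/2}}.\tag{2.4}$$

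**Step 4: conclusion.** Hölder's inequality gives
$$\|(F_j)\|_{L^q\ell^{q/2}}\le\|(F_j)\|_{L^q\ell^2}^{\frac2{q-2}}\,\|(F_j)\|_{L^q\ell^q}^{\frac{q-4}{q-2}}.$$
Combine this with (2.1), (2.2) and (2.4), and take the supremum over $a$. We get $K\le r^{1/2}+C_{q,\varepsilon}r^{e+3\varepsilon}K$, where
$$e=\frac{q-4}q-\frac2{q(q-2)}-\frac{q-4}{2q}=\frac{q^2-6q+4}{2q(q-2)}<0.$$
Choose $\varepsilon$, and then $r$, so that $C_{q,\varepsilon}r^{e+3\varepsilon}\le1/2$. In all cases $K\le\max(r,2r^{1/2})$. ∎

## 3. A multilinear estimate

Let $\tilde v$ be the space-time Fourier transform, and set
$$\|v\|_{X^{\sigma,b}}=\|\langle n\rangle^\sigma\langle\tau+n^3\rangle^b\tilde v\|_{\ell^2_nL^2_\tau},\qquad\|v\|_{Y^\sigma}=\|v\|_{X^{\sigma,1/2}}+\|\langle n\rangle^\sigma\tilde v\|_{\ell^2_nL^1_\tau}.$$
The space $Y^\sigma_\delta$ of restrictions to $[0,\delta]$ embeds in $C([0,\delta];H^\sigma)$.

Apply Theorem 4 separately to the frequencies $n\le0$ and $n>0$, conjugating in the second case. This gives
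$$\|e^{t\partial_x^3}\varphi\|_{L^{26/5}(\mathbb T^2)}\lesssim\|\varphi\|_{L^2}.$$
By the transference principle [16, Lemma 2.9] and summation over unit time intervals, $X^{0,b}\subset L^{26/5}(\mathbb R\times\mathbb T)$ for every $b>1/2$. Interpolating with $X^{0,0}=L^2$, we find $b_0\in(0,1/2)$ such that
$$X^{0,b_0}\subset L^q(\mathbb R\times\mathbb T),\qquad2\le q\le5.\tag{3.1}$$

We use the following known facts. "Solution" always means the solution they provide.

**Local theory** ([5]; [13, Theorem 1]; [14, §2]). Let $\sigma\ge1$ and $R>0$. There are $\delta>0$ and $C$, depending only on $f,\sigma,R$, with the following property. If $u(0)\in H^\sigma$ and $\|u(0)\|_{H^1}\le R$, then the solution exists on $[0,\delta]$, depends continuously on $u(0)$ in $H^\sigma$, and retains any higher regularity. Moreover a translate $v(t,x)=u(t,x+y(t))$ satisfies
$$\|v\|_{Y^\sigma_\delta}\le C\|u(0)\|_{H^\sigma},\qquad\|v\|_{Y^1_\delta}\le C.\tag{3.2}$$
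In the setting of Theorem 3, (3.2) also holds for $u=\pi_M\Phi_M(t)\varphi$, uniformly in $M$. Also $\Phi_M(t)\varphi\to\Phi(t)\varphi$ in $H^\sigma$ for every $t$ and every $\varphi\in H^\sigma$ [14, §2].

By the symmetry $(t,x)\mapsto(-t,-x)$, we only consider $t\ge0$.

For $\mathbf n=(n_1,\dots,n_m)$, let $N_1\ge\dots\ge N_m$ be the decreasing rearrangement of the numbers $\langle n_j\rangle$, and put $N_j=1$ for $j>m$. Write
$$\Lambda_m(B;u)=\sum_{n_1+\dots+n_m=0}B(\mathbf n)\,\hat u(n_1)\cdots\hat u(n_m).$$
In this sum $N_1\le mN_2$.

**Lemma 3.1.** Let $m\ge4$ and $|B|\le N_1^{2\sigma}N_3N_4N_5$. If $u$ is smooth and satisfies (3.2), then
$$\Big|\int_0^t\Lambda_m(B;u(t'))\,dt'\Big|\lesssim\|u(0)\|_{H^\sigma}^2,\qquad0\le t\le\delta.$$

*Proof.* The form $\Lambda_m$ is translation invariant, so we may replace $u$ by $v$. Splitting the sum and relabelling, we may assume $|n_1|\ge\dots\ge|n_m|$. With $k=\min(m,5)$ we then have
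$$|B|\lesssim\langle n_1\rangle^\sigma\langle n_2\rangle^\sigma\langle n_3\rangle\cdots\langle n_k\rangle.$$
In the first two factors use an extension of $v$ with $Y^\sigma$ norm $O(\|u(0)\|_{H^\sigma})$. In the others use an extension with $Y^1$ norm $O(1)$. Absorb $\mathbf 1_{[0,t]}$ into the first factor. This multiplication is bounded on $X^{\sigma,b_0}$, uniformly in $t$, because $b_0<1/2$.

Pass to space-time Fourier variables and replace each transform by its modulus, which changes none of these norms. Return to physical space and apply Hölder's inequality. The first $k$ factors, with their derivatives, are bounded in $L^k$ by (3.1). The others are bounded in $L^\infty$ because $\|\tilde v\|_{\ell^1_nL^1_\tau}\lesssim\|v\|_{Y^1}$. ∎

## 4. Modified energies and the proof of Theorem 1

Fix $\sigma\ge1$. Let $w$ be a real even function such that $\psi(x)=xw(x)$ is $C^4$, and put
$$E_w(u)=\sum_nw(n)|\hat u(n)|^2,\qquad[w]_\sigma=\sup_x\Big(\frac{|\psi'''(x)|}{\langle x\rangle^{2\sigma}}+\frac{|\psi''''(x)|}{\langle x\rangle^{2\sigma-1}}\Big).$$
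Write $\Psi(\mathbf n)=\sum_j\psi(n_j)$ and $\Omega(\mathbf n)=\sum_jn_j^3$.

**Lemma 4.1.** Suppose $[w]_\sigma\le1$. There are symmetric functions $A_d$ on $\{n_1+\dots+n_d=0\}$, for $d\ge3$, with the following properties.

(i) $|A_d|\lesssim N_1^{2\sigma}$.

(ii) $B_d:=\Psi-A_d\Omega$ vanishes for $d=3,4$, and $|B_d|\lesssim N_1^{2\sigma}N_4^2N_5$ for $d\ge5$.

(iii) Let $\mathbf n\in\mathbb Z^{d-1}$, $\mathbf m\in\mathbb Z^{e-1}$ and $k=\sum m_j=-\sum n_j$. Then
$$D_{d,e}(\mathbf n,\mathbf m):=k\big(A_d(k,\mathbf n)-A_e(-k,\mathbf m)\big)$$
satisfies $|D_{d,e}|\lesssim N_1^{2\sigma}N_3$, where the $N_j$ are computed from $(\mathbf n,\mathbf m)$.

*Proof.* For $\mathbf x=(x_1,x_2,x_3)\in\mathbb R^3$, put $x_4=-x_1-x_2-x_3$ and
$$\mathbf y=\tfrac12(x_1+x_2,\ x_1+x_3,\ x_1+x_4),\qquad a(\mathbf x)=\frac1{48}\int_{[-1,1]^3}\psi'''(\theta\cdot\mathbf y)\,d\theta.$$
The function $a$ is even, and
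$$|a(\mathbf x)|\lesssim\langle|\mathbf x|\rangle^{2\sigma},\qquad|\nabla a(\mathbf x)|\lesssim\langle|\mathbf x|\rangle^{2\sigma-1}.\tag{4.1}$$
The four numbers $\epsilon\cdot\mathbf y$ with $\epsilon\in\{\pm1\}^3$ and $\epsilon_1\epsilon_2\epsilon_3=1$ are $x_1,\dots,x_4$. Since $\psi$ is odd, three integrations give $24y_1y_2y_3\,a(\mathbf x)=\sum_{j\le4}\psi(x_j)$. The case $\psi=x^3$ of this identity reads $24y_1y_2y_3=\sum_{j\le4}x_j^3$. Hence
$$\sum_{j\le4}\psi(x_j)=a(\mathbf x)\sum_{j\le4}x_j^3.\tag{4.2}$$

Order $n_1,\dots,n_d$ by decreasing modulus, with positive entries first in case of ties, and set $A_d=a(n_1,n_2,n_3)$. This is a symmetric function, and (i) follows from (4.1).

For (ii), freeze the value of $A_d$ and put $\zeta(x)=\psi(x)-\psi'(0)x-A_dx^3$. Then $B_d=\sum_j\zeta(n_j)$, and (4.2) gives
$$B_d=\sum_{j\ge4}\zeta(n_j)-\zeta\Big(\sum_{j\ge4}n_j\Big).$$
This vanishes for $d=3,4$. Since $\zeta(0)=\zeta'(0)=\zeta''(0)=0$, we have $|\zeta'(x)|\lesssim N_1^{2\sigma}x^2$ for $|x|\le dN_1$. The mean value theorem gives the bound for $d\ge5$.

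For (iii), if $|k|\le2(d+e)N_3$ we use (i). Otherwise each of $\mathbf n$ and $\mathbf m$ has exactly one entry whose bracket exceeds $N_3$. The three largest entries of $(k,\mathbf n)$ are then $\pm(k,-k,0)+O(N_3)$, and the same holds for $(-k,\mathbf m)$. By evenness and (4.1), both $A_d(k,\mathbf n)$ and $A_e(-k,\mathbf m)$ equal $a(k,-k,0)+O(N_1^{2\sigma-1}N_3)$. Since $|k|\lesssim N_1$, (iii) follows. ∎

Let $u=\pi_Mu$ be a smooth solution of
$$\partial_tu=\kappa\,\partial_x^3u-\pi_M\partial_x\sum_dc_du^{d-1},$$
where $\kappa>0$, $M\le\infty$ and $\pi_\infty$ is the identity. Differentiating and symmetrizing, with the notation of (iii), we get
$$\frac d{dt}E_w=2i\sum_d\frac{c_d}d\Lambda_d(\Psi),$$
$$\frac d{dt}\Lambda_d(A_d)=-i\kappa\Lambda_d(A_d\Omega)-id\sum_ec_e\Lambda_{d+e-2}\big(\mathbf 1_{|k|\le M}\,kA_d(k,\mathbf n)\big).$$
Combine these identities, and symmetrize the resulting double sum under $(d,\mathbf n)\leftrightarrow(e,\mathbf m)$. This exchange replaces $k$ by $-k$, so
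$$\frac d{dt}\Big[E_w+\frac2\kappa\sum_d\frac{c_d}d\Lambda_d(A_d)\Big]=2i\sum_{d\ge5}\frac{c_d}d\Lambda_d(B_d)-\frac i\kappa\sum_{d,e}c_dc_e\Lambda_{d+e-2}\big(\mathbf 1_{|k|\le M}D_{d,e}\big).\tag{4.3}$$

**Proposition 4.2.** Let $u$ be a smooth solution of (1.1) with $\|u(0)\|_{H^1}\le R$. For $0\le t\le\delta$,
$$|E_w(u(t))-E_w(u(0))|\le C(f,\sigma,R)\,[w]_\sigma\,\|u(0)\|_{H^\sigma}^2.\tag{4.4}$$
In the setting of Theorem 3, the same holds for $u=\pi_M\Phi_M(t)\varphi$, uniformly in $M$.

*Proof.* By homogeneity assume $[w]_\sigma\le1$. Integrate (4.3) with $\kappa=1$. The right side is controlled by Lemmas 3.1 and 4.1. For the boundary terms, (i), Young's convolution inequality and (3.2) give
$$|\Lambda_d(A_d;u)|\lesssim\|u\|_{H^\sigma}^2\|\hat u\|_{\ell^1}^{d-2}\lesssim\|u(0)\|_{H^\sigma}^2.\qquad∎$$

By continuous dependence, (4.4) extends to $H^s$ solutions when $s\ge\sigma$ and $|w|\lesssim\langle x\rangle^{2s}$.

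**Proof of Theorem 1.** We may assume $u\ne0$. Put $Y(t)=\|u(t)\|_{H^s}^2$, and recall that the $L^2$ norm is conserved.

*Case $s\ge2$.* Take $w=|x|^{2s}$ and $\sigma=s-1$, and put $\theta=1/(s-1)\le1$. Interpolation between $H^1$ and $H^s$ gives $\|u\|_{H^{s-1}}^2\lesssim R^{2\theta}Y^{1-\theta}$. So for $0\le t'-t\le\delta$, (4.4) gives
$$|Y(t')^\theta-Y(t)^\theta|\le Y(t)^{\theta-1}|Y(t')-Y(t)|\le C.$$
Summing over consecutive time intervals proves (1.2).

*Case $1<s<2$.* Take $\sigma=1$ and $w(x)=x^4(L^2+x^2)^{s-2}$, with $L\ge1$. Then
$$|\psi'''(x)|\lesssim L^{2s-4}x^2,\qquad|\psi''''(x)|\lesssim L^{2s-4}|x|,\qquad\big||x|^{2s}-w(x)\big|\lesssim L^{2s-2}x^2.$$
For $L=1$ these follow by considering $|x|\le1$ and $|x|\ge1$ separately, and the general case follows by scaling. Thus $[w]_1\lesssim L^{2s-4}$. Iterating (4.4) and using the $H^1$ bound,
$$|Y(t)-Y(0)|\lesssim L^{2s-4}(1+t)+L^{2s-2}.$$
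The choice $L^2=1+t$ proves (1.3). ∎

## 5. Proof of Theorem 2

Call a tuple *resonant* if its sum and the sum of its cubes both vanish. An example is $(1,5,9,-7,-8)$.

### 5.1. Rescaling and averaging

Let $m\in\mathbb R$, and let $\phi$ be a real trigonometric polynomial with mean zero. Let $u_N$ solve (1.1) with data $m+N^{-1}\phi(Nx)$. If $|m|+\|\phi\|_{H^1}$ is small enough in terms of $f$ and $R$, then every $u_N$ is global with $\sup_t\|u_N\|_{H^1}\le R$.

By uniqueness $u_N$ is $2\pi/N$-periodic, so we can write
$$u_N(t,x)=m+N^{-1}v_N\big(t,N(x-f'(m)t)\big).$$
Here $v_N$ has mean zero, $v_N(0)=\phi$, and
$$\partial_tv_N=N^3\partial_x^3v_N-\partial_x\sum_{j\ge2}\frac{f^{(j)}(m)}{j!}N^{2-j}v_N^j.\tag{5.1}$$
We have $\|u_N\|_{\dot H^k}=N^{k-1}\|v_N\|_{\dot H^k}$. Hence (1.4) gives, for all $k\ge2$ and $T>0$,
$$\sup_N\ \sup_{0\le t\le TN^2}\|v_N(t)\|_{H^k}<\infty.\tag{5.2}$$

**Lemma 5.1.** Let $\kappa_N\to\infty$, and let $g_N$ be polynomials of bounded degree converging to $cv^l$. Suppose $v_N$ solves $\partial_tv=\kappa_N\partial_x^3v-\partial_xg_N(v)$ with $v(0)=\phi$, and is bounded in $C([0,T];H^k)$ for every $k$. Put $z^N_n(t)=e^{i\kappa_Nn^3t}\hat v_N(t,n)$. Then a subsequence of $z^N$ converges in every $C([0,T];H^k)$ to a solution of
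$$\dot z_n=-icn\sum_{(-n,n_1,\dots,n_l)\text{ resonant}}z_{n_1}\cdots z_{n_l},\qquad z_n(0)=\hat\phi(n),\tag{5.3}$$
with $z_0=0$ and $z_{-n}=\overline{z_n}$.

*Proof.* Both $z^N$ and $\dot z^N$ are bounded in every $H^k$, so the Arzelà–Ascoli theorem gives a convergent subsequence. In the integral equation for $z^N_n$, each nonresonant term carries a factor $e^{i\kappa_N\omega t}$ with $\omega\ne0$. It tends to zero by uniform convergence and the Riemann–Lebesgue lemma. Dominated convergence handles the sum over frequencies. ∎

### 5.2. Proof of (a)

Take $w=|x|^{2s}$ and define
$$\mathcal Q(\phi)=i\sum_{(n_1,\dots,n_5)\text{ resonant}}\Psi(\mathbf n)\,\hat\phi(n_1)\cdots\hat\phi(n_5).$$
This is real-valued and odd in $\phi$. The coefficient of $\hat\phi(1)\hat\phi(5)\hat\phi(9)\overline{\hat\phi(7)\hat\phi(8)}$ is
$$120\,i\,(1+5^r+9^r-7^r-8^r),\qquad r=2s+1\ge5.$$
It is nonzero because $7^5+8^5<9^5$. So $\mathcal Q\not\equiv0$. Since also $f^{(4)}\not\equiv0$, we can fix small $m$ and $\phi$ with
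$$c_*:=\tfrac1{60}f^{(4)}(m)\mathcal Q(\phi)>0.$$

Fix $T>0$ and apply Lemma 5.1 to (5.1), with $l=2$. A resonant triple has a zero entry, so the limit is the constant $z=\hat\phi$.

Now apply (4.3) to (5.1). Here $\kappa=N^3$, $c_5=N^{-2}f^{(4)}(m)/24$, and $c_d=O(N^{3-d})$ in general. By (5.2),
$$E_w(v_N(T))-E_w(\phi)=\frac{if^{(4)}(m)}{60N^2}\int_0^T\Lambda_5(B_5;v_N)\,dt+O(N^{-3}).$$
As in Lemma 5.1, only resonant terms survive in the limit, and $B_5=\Psi$ on them. So along a subsequence the right side equals $N^{-2}(c_*T+o(1))$.

For $Y=\|u_N\|_{H^s}^2$ this means
$$Y(0)=N^{2s-2}(E_w(\phi)+o(1)),\qquad Y(T)-Y(0)=N^{2s-4}(c_*T+o(1)).$$
With $\theta=1/(s-1)$ we conclude that
$$Y(T)^\theta-Y(0)^\theta\longrightarrow\theta E_w(\phi)^{\theta-1}c_*T.$$
The coefficient of $T$ is positive and independent of $T$, which proves (a). ∎

### 5.3. A closed chain of resonances

**Lemma 5.2.** Fix $K\ge2$. For all large $J$ there is a set $S$ of $4J+1$ distinct positive integers $n_0$ and $n_j,\alpha_j,\beta_j,\gamma_j$ ($1\le j\le J$) with the following properties.

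(i) Each quintuple $(-n_{j-1},n_j,\beta_j,\gamma_j,-\alpha_j)$ is resonant.

(ii) Up to order and overall sign, these are the only resonant quintuples of nonzero integers with at least four entries in $\pm S$.

(iii) $n_J\ge Kn_0$, $n_j\asymp n_0$, and $\alpha_j,\beta_j,\gamma_j\asymp J^{-1/3}n_0$, with constants depending only on $K$.

*Proof.* It suffices to find rational numbers and then clear denominators.

*A parametrization.* Put
$$\nu=1+2xy-xy^2,\qquad\nu'=1+2xy+x^2y,$$
$$\alpha=(x+y)(1+xy),\qquad\beta=\alpha-x\nu,\qquad\gamma=\alpha-y\nu'.$$
Then $\beta+\gamma=x+y$ and $k:=\nu'-\nu=xy(x+y)=\alpha-\beta-\gamma$. Moreover
$$\alpha^3-\beta^3-\gamma^3=k^3+3(\alpha-\beta)(\alpha-\gamma)(\beta+\gamma)=k^3+3k\nu\nu'=\nu'^3-\nu^3.$$
So $\xi(x,y)=(\nu',\beta,\gamma,-\alpha)/\nu$ lies on
$$V=\Big\{\xi\in\mathbb C^4:\ \sum\xi_i=\sum\xi_i^3=1\Big\}.$$
The surface $V$ is an affine part of the smooth Clebsch cubic, so it is irreducible. We can recover $x=(\alpha-\beta)/\nu$ and $y=(\alpha-\gamma)/\nu'$ from $\xi$. Hence the parametrization has Zariski dense image in $V$.

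*Identities on $V^J$.* For $(\xi^{(1)},\dots,\xi^{(J)})\in V^J$, define
$$n_0=1,\qquad(n_j,\beta_j,\gamma_j,-\alpha_j)=n_{j-1}\xi^{(j)}.$$
Let $(m_i)$ be the list of these $4J+1$ signed quantities, and let $(e_i)$ be the standard basis of $\mathbb Z^{4J+1}$. For $\ell\in\mathbb Z^{4J+1}$ put
$$L_1(\ell)=\sum\ell_im_i,\qquad L_3(\ell)=\sum\ell_im_i^3.$$
Let $\rho_j$ have coordinate $1$ at the four entries of block $j$, coordinate $-1$ at $n_{j-1}$, and $0$ elsewhere. Both $L_1$ and $L_3$ vanish on the lattice $\mathcal L$ generated by the $\rho_j$.

A nonzero vector $\sum t_j\rho_j$ has $\ell^1$ norm at least $3\sum|t_j|+2$. So the only nonzero elements of $\mathcal L$ of norm at most $5$ are the $\pm\rho_j$.

**Claim.** If $L_1(\ell)^3=L_3(\ell)$ identically on $V^J$, then $\ell\equiv0$ or $\ell\equiv\pm e_i$ modulo $\mathcal L$, for some $i$.

We use induction on $J$. For $J=0$ the hypothesis is $\ell^3=\ell$. For $J\ge1$ write $\ell=(\ell',\ell_1,\dots,\ell_4)$, separating the last block. If $\ell_1=\dots=\ell_4$, subtract $\ell_1\rho_J$ and apply the induction hypothesis.

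Otherwise take any labelling $\{a,b,c,d\}=\{1,2,3,4\}$ with $\ell_a\ne\ell_b$. Restrict $\xi^{(J)}$ to the line $(\xi_a,\xi_b,\xi_c,\xi_d)=(t,-t,1,0)$, which lies in $V$. With $n=n_{J-1}$ we get
$$\big((\ell_a-\ell_b)nt+\ell_cn+L_1(\ell')\big)^3=(\ell_a-\ell_b)n^3t^3+\ell_cn^3+L_3(\ell').$$
Comparing coefficients in $t$ gives $|\ell_a-\ell_b|=1$ and, identically on $V^{J-1}$,
$$L_1(\ell')=-\ell_cn,\qquad L_3(\ell')=-\ell_cn^3.$$
Exchanging $c$ and $d$ gives $\ell_c=\ell_d$.

Subtract $\ell_c\rho_J$ from $\ell$. Any two unequal coordinates of the last block differ by $1$, so that block now has one entry $\pm1$ and three zeros. The new $\ell'$ satisfies $L_1(\ell')=L_3(\ell')=0$. By induction $\ell'\in\mathcal L$, since $\ell'\equiv\pm e_i$ would give $L_1(\ell')\not\equiv0$. This proves the claim.

*Choice of parameters.* Let $\eta=(K/J)^{1/3}$ and $\xi^{(j)}=\xi(x_j,y_j)$. By the claim and Zariski density, we can choose rational $x_j,y_j\in(\eta,2\eta)$ outside the zero sets of finitely many nonzero rational functions, so that at this point
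$$|\ell|_1\le4\ \text{ and }\ L_1(\ell)^3=L_3(\ell)\quad\Longrightarrow\quad\ell\equiv0\ \text{ or }\ \ell\equiv\pm e_i\pmod{\mathcal L}.\tag{5.4}$$
For small $\eta$ we have $1+\eta^3\le\nu'/\nu\le1+16\eta^3$, and $\alpha,\beta,\gamma$ are positive and comparable to $\eta$. This gives (i) and (iii).

If $|m_i|=|m_{i'}|$ with $i\ne i'$, then $L_1$ and $L_3$ vanish at one of the vectors $e_i\pm e_{i'}$. By (5.4) this vector lies in $\mathcal L$, which is impossible because its norm is $2$. So the numbers are distinct.

Finally, let $(k_1,\dots,k_5)$ be resonant, with $k_1,\dots,k_4\in\pm S$ and $k_5\ne0$. The first four entries define a vector $\ell$ with $|\ell|_1\in\{0,2,4\}$, $L_1(\ell)=-k_5$ and $L_3(\ell)=-k_5^3$. By (5.4), $\ell\mp e_i\in\mathcal L$ for some $i$. This vector has odd norm at most $5$, so it equals $\pm\rho_j$. This proves (ii). ∎

### 5.4. Proof of (b)

Consider (5.3) with $c=1$ and $l=4$, and call its time variable $\tau$.

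*Smooth solutions initially supported in $\pm S$ stay there.* Put $Z=\sum_{n\notin\pm S}|z_n|^2$. Symmetrizing,
$$\dot Z=\frac{2i}5\sum_{(k_1,\dots,k_5)\text{ resonant}}\Big(\sum_{k_j\notin\pm S}k_j\Big)z_{k_1}\cdots z_{k_5}.$$
The inner sum equals $-\sum_{k_j\in\pm S}k_j$, so it is bounded. By (ii), every nonzero term has at least two entries outside $\pm S$. Hence $|\dot Z|\le C_S\|z\|_{\ell^1}^3Z$, and $Z\equiv0$ by Gronwall's inequality.

*The finite system.* Put $b_j=24(n_{j-1}n_j\alpha_j\beta_j\gamma_j)^{1/2}$ and substitute
$$z_{n_j}=\sqrt{n_j}\,X_j,\qquad z_{\alpha_j}=i\sqrt{\alpha_j}\,U_j,\qquad z_{\beta_j}=\sqrt{\beta_j}\,W_j,\qquad z_{\gamma_j}=\sqrt{\gamma_j}\,W_j,$$
with $X_j,U_j,W_j$ real. By (i) and (ii), the system becomes
$$\dot X_j=g_jX_{j-1}-g_{j+1}X_{j+1},\qquad\dot U_j=-b_jX_{j-1}X_jW_j^2,\qquad\dot W_j=b_jX_{j-1}X_jU_jW_j,$$
where $g_j=b_jU_jW_j^2$ and $g_0=g_{J+1}=0$.

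For $1\le j\le J$ let
$$\omega_j=\sqrt{j(J+1-j)}\in[J^{1/2},J],\qquad P_j=J^{5/8}\Big(\frac{b_1\omega_j}{b_jJ}\Big)^{2/3}.$$
Then $2b_jP_j^{3/2}=\lambda\omega_j$ for some $\lambda>0$ independent of $j$. By (iii) the $b_j$ are all comparable, so
$$J^{7/24}\lesssim P_j\lesssim J^{5/8},\qquad\omega_jP_j^{-2}\lesssim J^{1/12}\omega_j^{-1/3}\le J^{-1/12}.$$

Take the initial data $X=(1,0,\dots,0)$, $U_j=\sqrt{P_j}$ and $W_j=\sqrt{2P_j}$. Then $\sum X_j^2=1$ for all time. The quantity $q_j=\sum_{i\ge j}X_i^2\in[0,1]$ satisfies $\dot q_j=2g_jX_{j-1}X_j$. It follows that $U_j^2=P_j-q_j$ and $W_j^2=2P_j+q_j$. So the solution is global, $g_j>0$, and
$$g_j^2=b_j^2\big(4P_j^3-3P_jq_j^2-q_j^3\big).$$
There is no term linear in $q_j$. Therefore
$$|g_j-\lambda\omega_j|\lesssim\lambda\omega_jP_j^{-2}\lesssim\lambda J^{-1/12}.$$

If each $g_j$ is replaced by $\lambda\omega_j$, the equation for $X$ is linear and skew-symmetric. Its solution with our data is
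$$\binom Jj^{1/2}\sin^j(\lambda\tau)\cos^{J-j}(\lambda\tau),\qquad 0\le j\le J,$$
which equals $(0,\dots,0,1)$ at $\tau_*=\pi/(2\lambda)$. The difference between the two tridiagonal matrices has norm $O(\lambda J^{-1/12})$. So Duhamel's formula gives $X_J(\tau_*)=1+O(J^{-1/12})$. Consequently
$$\|z(\tau_*)\|_{\dot H^s}^2\ge2n_J^{2s+1}\big(1-O(J^{-1/12})\big),\qquad\|z(0)\|_{\dot H^s}^2=2n_0^{2s+1}\big(1+O(J^{\frac{13}8-\frac{2s+1}3})\big).$$
For $s\ge2$ the last error is $O(J^{-1/24})$. Since $n_J\ge Kn_0$, we can fix $J$ so large that
$$\|z(\tau_*)\|_{\dot H^s}>K\|z(0)\|_{\dot H^s}.\tag{5.5}$$

*Return to the PDE.* Replace $z(\tau)$ by $\epsilon z(\epsilon^3\tau)$ and $\tau_*$ by $\epsilon^{-3}\tau_*$. This preserves (5.3) and (5.5), and makes the function $\phi$ with $\hat\phi=z(0)$ as small as §5.1 requires. Take $m=0$.

In the time $\tau=t/N^2$, equation (5.1) has $\kappa_N=N^5$ and $g_N(v)\to v^4$. By (5.2), Lemma 5.1 applies on $[0,\tau_*]$. The limit is supported in $\pm S$, so it equals $z$ by uniqueness for ODEs. With $T_N=\tau_*N^2$ we get, along a subsequence,
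$$N^{1-s}\big(\|u_N(T_N)\|_{H^s}-K\|u_N(0)\|_{H^s}\big)\longrightarrow\|z(\tau_*)\|_{\dot H^s}-K\|z(0)\|_{\dot H^s}>0.$$
Since $N^{s-1}=(T_N/\tau_*)^{(s-1)/2}$, this proves (b). ∎

## 6. Proof of Theorem 3

Let $\sigma_0=\max(1,s-1)$ and fix $\sigma\in(\sigma_0,s-\frac12)$. Then $\mu_s$ is a Gaussian measure on $H^\sigma$. Fix $t$, and put
$$G^M(\varphi)=E(\pi_M\Phi_M(t)\varphi)-E(\pi_M\varphi).$$
The low modes conserve the $L^2$ norm and the Hamiltonian, and the high modes evolve linearly. So $\Phi_M$ maps each ball of $H^1$ into a larger ball, uniformly in $M$ and in time. We may therefore iterate (3.2) and (4.4). Below, $\|\varphi\|_{H^1}\le R$, and constants depend on $t$ and $R$ but not on $M$.

*Uniform bound.* The weight $w=\langle x\rangle^{2s}$ has $[w]_{\sigma_0}<\infty$. By (4.4) and interpolation with $H^1$,
$$|G^M(\varphi)|\le C\|\varphi\|_{H^{\sigma_0}}^2\le C'\|\varphi\|_{H^\sigma}^{2\theta},\qquad\theta=\frac{\sigma_0-1}{\sigma-1}<1.\tag{6.1}$$
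By Fernique's theorem [8], the exponential of the right side lies in $L^q(\mu_s)$ for all $q<\infty$. If $s\le2$ then $\theta=0$, and it is bounded.

*Convergence.* Let $\chi\in C_c^\infty(\mathbb R)$ be even and equal to $1$ near $0$. Put $w_L=(1-\chi(\cdot/L))w$. Then $[w_L]_\sigma\lesssim L^{2(s-1-\sigma)}$. By (4.4), the contribution of $w_L$ to $G^M(\varphi)$ is $O(L^{2(s-1-\sigma)}\|\varphi\|_{H^\sigma}^2)$, which tends to $0$ as $L\to\infty$, uniformly in $M$.

The contribution of $w-w_L$ involves finitely many modes. It converges as $M\to\infty$ because $\Phi_M(t)\varphi\to\Phi(t)\varphi$. Hence $G^M(\varphi)$ has a limit $G_t(\varphi)$ for every $\varphi\in H^\sigma$, and $G_t$ satisfies (6.1).

*The density.* The law of the low modes has density proportional to $e^{-E(\pi_M\varphi)/2}$. The flow on the mean-zero low modes is Hamiltonian, so it preserves Lebesgue measure. The flow on the high modes preserves their Gaussian law. Thus, for bounded Borel $h$,
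$$\int h\,d\mu_s=\int h(\Phi_M(t)\varphi)\,e^{-G^M(\varphi)/2}\,d\mu_s(\varphi).$$

Let $h$ be bounded and continuous on $H^\sigma$, and vanish outside a ball of $H^1$. Then the integrand on the right vanishes outside a ball of $H^1$ independent of $M$. By (6.1) and dominated convergence,
$$\int h\,d\mu_s=\int h(\Phi(t)\varphi)\,e^{-G_t(\varphi)/2}\,d\mu_s(\varphi).$$
Such functions $h$ determine the two Borel measures, so the identity holds for all nonnegative Borel $h$. Since $\Phi(t)$ is a homeomorphism of $H^\sigma$, we may take $h=\mathbf 1_{\Phi(t)A}$. This completes the proof. ∎

## References

1. N. Accomazzo, F. Di Plinio, P. Hagelstein, I. Parissis, L. Roncal, *Directional square functions*, arXiv:2004.06509.
2. J. Bourgain, *Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II*, Geom. Funct. Anal. 3 (1993).
3. M. Christandl, N. Datta, A. Ekert, A. Landahl, *Perfect state transfer in quantum spin networks*, Phys. Rev. Lett. 92 (2004).
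4. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$*, J. Amer. Math. Soc. 16 (2003).
5. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Multilinear estimates for periodic KdV equations, and applications*, J. Funct. Anal. 211 (2004).
6. J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Transfer of energy to high frequencies in the cubic defocusing nonlinear Schrödinger equation*, Invent. Math. 181 (2010).
7. A. Córdoba, C. Fefferman, *A weighted norm inequality for singular integrals*, Studia Math. 57 (1976).
8. X. Fernique, *Intégrabilité des vecteurs gaussiens*, C. R. Acad. Sci. Paris 270 (1970).
9. A. Cushman, C. Demeter, S. Wu, *Near optimal three-fold additive energy bound for points on convex curves*, arXiv:2608.12316.
10. Y. Deng, C. Fan, S. Guo, Z. Guo, Y. Luo, *Sharp Strichartz estimates on the one-dimensional torus*, arXiv:2609.18670.
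11. P. Gressman, L. Pierce, J. Roos, P.-L. Yung, *A new type of superorthogonality*, Proc. Amer. Math. Soc. 152 (2024).
12. N. H. Katz, *Maximal operators over arbitrary sets of directions*, Duke Math. J. 97 (1999).
13. S. Oh, A. Stefanov, *Smoothing and growth bound of periodic generalized Korteweg–de Vries equation*, J. Hyperbolic Differ. Equ. 18 (2021); arXiv:2001.08984.
14. F. Planchon, N. Tzvetkov, N. Visciglia, *Modified energies for the periodic generalized KdV equation and applications*, Ann. Inst. H. Poincaré C 40 (2023); arXiv:2107.01926.
15. G. Staffilani, *On solutions for periodic generalized KdV equations*, Int. Math. Res. Not. (1997).
16. T. Tao, *Nonlinear Dispersive Equations: Local and Global Analysis*, CBMS 106, Amer. Math. Soc., 2006.
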